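# Independent sets of linear size in ℵ₁-chromatic graphs: a problem of Erdős, Hajnal and Szemerédi is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős, Hajnal and Szemerédi asked whether there is a graph with $\aleph_1$ vertices and chromatic number $\aleph_1$ in which every $n$ vertices contain an independent set of size at least $\varepsilon n$, for a fixed $\varepsilon>0$. We prove that this is independent of ZFC. The answer is yes under the Continuum Hypothesis and no under the Proper Forcing Axiom. The consistency of the negative answer needs no large cardinals.

## 1. Introduction

Write $\mathfrak c=2^{\aleph_0}$ and let $0<\varepsilon\le1$. Call a graph **$\varepsilon$-filling** if every finite set $A$ of vertices has an independent subset of size at least $\varepsilon|A|$. Equivalently, its Hall ratio is at most $1/\varepsilon$, or its finite independent sets form an $\varepsilon$-filling family in the sense of [4].

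The following question goes back to Erdős, Hajnal and Szemerédi [10]. It is the linear form of Erdős Problem 75 in [6].

**Problem.** Is there a graph with $\aleph_1$ vertices and chromatic number $\aleph_1$ that is $\varepsilon$-filling for some $\varepsilon>0$?

### Previous results

- For every $\varepsilon<1/2$ there are $\varepsilon$-filling graphs of arbitrarily large chromatic number [10]. The uncountably chromatic ones constructed there have more than $\mathfrak c$ vertices.
- For every $l$, Avart, Łuczak and Rödl [3] found in ZFC a graph of size and chromatic number $\aleph_1$ whose $n$-vertex subgraphs have chromatic number $O(\log^{(l)}n)$, where $\log^{(l)}$ is the iterated logarithm. This gives independent sets of size $\Omega(n/\log^{(l)}n)$.
- The iterated logarithm can be replaced by any prescribed function tending to infinity. Komjáth and Shelah [11] proved this consistent, and Lambie-Hanson [12] derived it from $\diamondsuit$.
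- Finite graphs of bounded Hall ratio can have arbitrarily large fractional chromatic number, by Dvořák, Ossona de Mendez and Wu [9]. Their bound on the Hall ratio was improved by Steiner [15]. As reported in [5], Rigaud and Walczak have announced the bound $3$ using Burling graphs, and Davies, Hatzel and Yepremyan any bound greater than $2$.

The lower bounds above for $\aleph_1$ vertices are all sublinear. To my knowledge, neither answer to the Problem was known to be consistent.

### New results

**Theorem A.** In ZFC there is a triangle-free $\frac13$-filling graph with $\mathfrak c$ vertices and chromatic number $\aleph_1$. It remains uncountably chromatic in every ccc forcing extension.

**Theorem B.** Consider the statement

> (N) Every graph with $\aleph_1$ vertices that is $\varepsilon$-filling for some $\varepsilon>0$ is countably chromatic.

The Proper Forcing Axiom (PFA) implies (N). Moreover, if ZFC is consistent, then so is ZFC + (N).

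**Corollary.** If ZFC is consistent, it does not decide the Problem. The positive answer follows from CH and is also consistent with $\mathrm{MA}+\neg\mathrm{CH}$.

For the last assertion, take the graph of Theorem A in a model of GCH and force $\mathrm{MA}+\neg\mathrm{CH}$ by a ccc poset. Since PFA implies $\mathfrak c=\aleph_2$, Theorem B also shows that the size $\mathfrak c$ in Theorem A is optimal under PFA.

### Method

Theorem B starts from the idea with which Avilés, Plebanek and Rodríguez [4] turned filling families into measure-filling families in their work on the McShane integral. A piece of a partition contributes its whole weight as soon as it is met once. One can therefore simulate weights by choosing the right number of points in each piece, and a statement about counting becomes a statement about measure [4, Definition 1.1 and Theorem 4.1].

In a graph, this argument needs pieces whose points can stand in for one another. Single vertices need not have such copies, but nonprincipal ultrafilters supply them. In Section 3 we apply the argument to a limit graph $G^*$ whose vertices are ultrafilters, and obtain countable colourings of its subgraphs of size $\mathfrak c$. In Section 4 a proper forcing converts such a colouring into a countable colouring of $G$.

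The graph of Theorem A is a transfinite version of Burling's construction [7], in the tree form of Pournajafi and Trotignon [13]. The finite estimate in Lemma 2.1 corresponds to the bound announced by Rigaud and Walczak; we give a full proof.

## 2. Proof of Theorem A

Let $T$ be the set of all sequences of countable ordinal length with entries in $\mathfrak c$. Order $T$ by end-extension $\sqsubseteq$, and write $\sqsubset$ for the strict order. Then $|T|=\mathfrak c$, and the union of a countable chain in $T$ belongs to $T$. Fix a surjection $\pi:\mathfrak c\setminus\{0\}\to T$.

The vertices of the graph $B$ are the sequences $x^\frown a$ with $x\in T$ and $0<a<\mathfrak c$. For vertices $w=x^\frown a$ and $u$, put
$$
w\to u\quad\Longleftrightarrow\quad x^\frown0\ \sqsubset\ u\ \sqsubseteq\ x^\frown0^\frown\pi(a).
$$
The edges of $B$ are these arcs with the direction forgotten. Two facts are immediate.

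1. If $w\to u$, then $u$ is longer than $w$ and incomparable with $w$.
2. The out-neighbours of a vertex form a chain.

Colouring by length gives $\chi(B)\le\aleph_1$. The shortest vertex of a triangle would have two adjacent out-neighbours, which facts 1 and 2 exclude. So $B$ is triangle-free. It clearly has $\mathfrak c$ vertices.

**Lemma 2.1.** $B$ is $\frac13$-filling.

*Proof.* Let $A$ be a finite set of vertices, and let $\alpha$ be the largest size of an independent subset of $A$. Let $L$ be the set of $\sqsubseteq$-maximal elements of $A$.

Since $L$ is an antichain, each vertex has at most one out-neighbour in $L$. The shortest vertex of a cycle in $L$ would have two. Hence $L$ induces a forest, and $|L|\le2\alpha$.

For $h\in A\setminus L$, let $S(h)$ be the set of minimal elements of $\{w\in A:h\sqsubset w\}$. These sets are nonempty and pairwise disjoint. Choose $s(h)\in S(h)$ of greatest length.

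We claim that $s(h)=x^\frown a$ has no out-neighbour $u\in A$. Otherwise $h\sqsubseteq x\sqsubset u$, so some $w\in S(h)$ satisfies $w\sqsubseteq u$. As $w$ is no longer than $s(h)$, we have $w\sqsubseteq x^\frown0$. But $x^\frown0$ is not a vertex, so $w\sqsubseteq x\sqsubset s(h)$. This contradicts the minimality of $s(h)$.

The vertices $s(h)$ are therefore distinct and independent. Thus $|A\setminus L|\le\alpha$, and $|A|\le3\alpha$. ∎

A subset of $T$ is *open* if it is closed under extension, and *dense* if every element of $T$ has an extension in it. The next lemma is a case of Easton's lemma. Here $T$ and $B$ always denote the ground-model objects.

**Lemma 2.2.** In any ccc extension, including the ground model itself, countably many dense open subsets of $T$ have a common element.

*Proof.* Suppose that $\dot D$ is forced to be dense open, and let $x\in T$. Recursively choose an increasing sequence $(x_\xi)$ above $x$ and an antichain $(q_\xi)$ with $q_\xi\Vdash x_\xi\in\dot D$. This can be continued at any countable stage at which the antichain is not maximal. By the ccc, it reaches a maximal antichain at a countable stage. The union of the $x_\xi$ is then forced to lie in $\dot D$.

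Do this successively for countably many names, and take the union. ∎

**Lemma 2.3.** In any ccc extension, $B$ has no proper colouring $f:V(B)\to\omega$.

*Proof.* Let $f:V(B)\to\omega$ be any function. Let $D_n$ be the set of $x\in T$ such that either

- no vertex $w\sqsupset x$ has colour $n$, or
- for every $y\sqsupseteq x$, some vertex $u\sqsupset y$ has colour $n$.

Each $D_n$ is dense open. Choose $x\in\bigcap_nD_n$, and let $C$ be the set of colours of vertices $w\sqsupset x$. For $n\in C$ the second alternative holds at $x$, so
$$
D_n'=\{t\in T:\ \text{some vertex }u\text{ with }x^\frown0\sqsubset u\sqsubseteq x^\frown0^\frown t\text{ has colour }n\}
$$
is dense open. Choose $t\in\bigcap_{n\in C}D'_n$ and $a\neq0$ with $\pi(a)=t$. The vertex $x^\frown a$ has a neighbour of every colour in $C$, and its own colour lies in $C$. ∎

This proves Theorem A.

## 3. From counting to measure

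Let $G$ be a graph on $\omega_1$, and let $\Gamma(v)$ be the set of neighbours of $v$. If $U$ is an ultrafilter on a countable ordinal $\delta$ and $Y\subseteq\omega_1$, we abbreviate $Y\cap\delta\in U$ to $Y\in U$. Put
$$
\Gamma(U)=\{v<\omega_1:\Gamma(v)\in U\}.
$$

The vertices of the **limit graph** $G^*$ are the nonprincipal ultrafilters on infinite countable ordinals. If $U$ is on $\delta$, $U'$ is on $\delta'$ and $\delta<\delta'$, then
$$
U\text{ and }U'\text{ are adjacent}\quad\Longleftrightarrow\quad\Gamma(U)\in U'.
$$
Ultrafilters on the same ordinal are not adjacent.

**Lemma 3.1.** Suppose that $G$ is $\varepsilon$-filling. Let $U_1,\dots,U_n$ be distinct vertices of $G^*$, with nonnegative integer weights $m_1,\dots,m_n$. Then some $G^*$-independent subset of $\{U_1,\dots,U_n\}$ has weight at least $\varepsilon\sum_i m_i$.

*Proof.* List the ultrafilters so that their underlying ordinals are nondecreasing. We choose pairwise disjoint sets $A_n,A_{n-1},\dots,A_1\subseteq\omega_1$, in this order, with $|A_i|=m_i$. Whenever $i<j$ and $U_i,U_j$ are adjacent, we require
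$$
A_j\subseteq\Gamma(U_i)\qquad\text{and}\qquad A_i\subseteq\bigcap_{v\in A_j}\Gamma(v).
$$
The first requirement confines $A_j$ to a set in $U_j$, by adjacency. Once it is met, the second confines $A_i$ to a set in $U_i$. So each $A_i$ has to be chosen inside finitely many members of $U_i$, avoiding finitely many points. This is possible because $U_i$ is nonprincipal.

Now take a $G$-independent set $F\subseteq\bigcup_iA_i$ with $|F|\ge\varepsilon\sum_i m_i$, and keep the pieces that it meets:
$$
I=\{U_i:F\cap A_i\ne\emptyset\}.
$$
The weight of $I$ is at least $|F|$. If $U_i$ and $U_j$ are adjacent, every point of $A_i$ is adjacent to every point of $A_j$. Hence $I$ is independent. ∎

**Proposition 3.2.** If $G$ is $\varepsilon$-filling, then $G^*[X]$ is countably chromatic for every set $X$ of at most $\mathfrak c$ vertices of $G^*$.

*Proof.* Let $Y\subseteq X$ be finite. By scaling and continuity, Lemma 3.1 holds for all nonnegative real weights on $Y$. The minimax theorem then gives a probability distribution $\mu_Y$ on the independent subsets of $Y$ that covers each member of $Y$ with probability at least $\varepsilon$.

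Regard the $\mu_Y$ as Radon measures on the compact space $K\subseteq2^X$ of independent sets, and let $\mu$ be a weak* cluster point of this net. The clopen sets $E_U=\{I\in K:U\in I\}$ satisfy $\mu(E_U)\ge\varepsilon$, and adjacent vertices have disjoint sets.

The rest is the known fact that measure algebras of size at most $\mathfrak c$ are $\sigma$-linked [8]; here is a direct argument. Put $g_U=1_{E_U}-\mu(E_U)$ in real $L^2(\mu)$. Then $\|g_U\|\le\frac12$, and
$$
\langle g_U,g_{U'}\rangle=-\mu(E_U)\mu(E_{U'})\le-\varepsilon^2\qquad\text{for adjacent }U,U'.\tag{1}
$$
The closed span of the $g_U$ has an orthonormal basis $(e_t)$ indexed by a subset of $\mathbb R$. For each $U$ choose
$$
g'_U=\sum_{i<n}q_ie_{t_i}\qquad\text{with}\qquad\|g_U-g'_U\|<\varepsilon^2/2,
$$
where the $q_i$ are rational and the $t_i$ are distinct. Choose pairwise disjoint intervals $J_i\ni t_i$ with rational endpoints. Colour $U$ by the sequence $(q_i,J_i)_{i<n}$. There are countably many colours.

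If $U$ and $U'$ have the same colour, any basis vector occurring in both $g'_U$ and $g'_{U'}$ has the same coefficient in both. Hence $\langle g'_U,g'_{U'}\rangle\ge0$. All four vectors have norm at most $1$, so $\langle g_U,g_{U'}\rangle>-\varepsilon^2$. By (1), $U$ and $U'$ are not adjacent. ∎

## 4. Forcing a countable colouring

Fix an $\varepsilon$-filling graph $G$ on $\omega_1$. From now on we use only the conclusion of Proposition 3.2.

Conditions will be finite partial colourings of $G$ in which each vertex carries finitely many ultrafilters that imitate it over elementary submodels. In model-theoretic language, these are coheirs. The use of matrices of models as side conditions is due to Todorčević [16]; we use the formulation of Asperó and Mota [2].

### 4.1. Ultrafilters and models

For infinite $\delta<\omega_1$ and $n<\omega$, we define a set $\mathscr W_{\delta,n}$ of ultrafilters on the set $\delta^n$ of $n$-tuples.

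The set $\mathscr W_{\delta,0}$ consists of the unique ultrafilter on the one-point set $\delta^0$. Let $W\in\mathscr W_{\delta,n}$, and let $F$ be a countable family of subsets of $\delta^{n+1}$. If some ultrafilter on $\delta^{n+1}$ includes $F$ and projects to $W$ on the first $n$ coordinates, choose one and call it $\operatorname{ext}(\delta,n,W,F)$. Let $\mathscr W_{\delta,n+1}$ consist of all ultrafilters so chosen.

The union $\mathscr W$ of all these sets has size at most $\mathfrak c$. For $W\in\mathscr W_{\delta,n}$ and $j<n$, let $W[j]$ be its $j$th marginal, which is an ultrafilter on $\delta$. Let $X$ be the set of all nonprincipal marginals of members of $\mathscr W$. By Proposition 3.2, we can fix a proper colouring
$$
\kappa:X\to\omega
$$
of $G^*[X]$. Fix also an injection $\iota:\mathscr W\to\mathcal P(\omega)$.

Put $\theta=\mathfrak c^+$ and $\mathbf a=(G,\operatorname{ext},\kappa,\iota)\in H(\theta)$. A **model** is a countable $N\prec H(\theta)$ with $\mathbf a\in N$. Its *height* is $\delta_N=N\cap\omega_1$. An *isomorphism* of models is an $\in$-isomorphism fixing $\mathbf a$.

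By $\in$-induction, an isomorphism fixes every hereditarily countable set in its domain. Because of $\iota$, it also fixes every member of $\mathscr W$ in its domain.

Let $N$ be a model of height $\delta$, and let $\bar v\in(\omega_1\setminus\delta)^n$. Define the hereditarily countable set
$$
F(N,\bar v)=\{S\cap\delta^n:\ S\in N,\ \bar v\in S\subseteq\omega_1^n\}.
$$
We say that $W\in\mathscr W_{\delta,n}$ **fits** $(N,\bar v)$ if $F(N,\bar v)\subseteq W$. In that case, for $j<n$ and every $Y\subseteq\omega_1$ in $N$,
$$
v_j\in Y\quad\Longleftrightarrow\quad Y\in W[j].\tag{2}
$$
To see this, apply the definition to $\{\bar y:y_j\in Y\}$ or its complement. Taking $Y=\{\alpha\}$ for $\alpha<\delta$ shows that every $W[j]$ is nonprincipal.

**Lemma 4.1.** If $W$ fits $(N,\bar v)$ and $\delta\le v<\omega_1$, then $\operatorname{ext}(\delta,n,W,F(N,\bar v^\frown v))$ is defined. It fits $(N,\bar v^\frown v)$ and projects to $W$.

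*Proof.* Let $S\in N$ with $\bar v^\frown v\in S\subseteq\omega_1^{n+1}$, and let $S'$ be its projection to the first $n$ coordinates. Then $\bar v\in S'\in N$, so $S'\cap\delta^n\in W$. By elementarity, $S'\cap\delta^n$ is the projection of $S\cap\delta^{n+1}$. Hence $S\cap\delta^{n+1}$ meets $Z\times\delta$ for every $Z\in W$.

Since $F(N,\bar v^\frown v)$ is closed under finite intersections, the required ultrafilter exists. ∎

A finite set $\mathcal N$ of models is **symmetric** if it has the following properties.

- **(S1)** For $N,N'\in\mathcal N$ of equal height, there is a (unique) isomorphism $\Psi_{N,N'}:N\to N'$, and it fixes $N\cap N'$ pointwise.
- **(S2)** If $K,N\in\mathcal N$ and $\delta_K<\delta_N$, then $K\in N'$ for some $N'\in\mathcal N$ of height $\delta_N$.
- **(S3)** If $K,N,N'\in\mathcal N$, $K\in N$ and $\delta_N=\delta_{N'}$, then $\Psi_{N,N'}(K)\in\mathcal N$.

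We use the following standard result.

**Amalgamation lemma** ([2, Section 2]; Lemma 2.3(iii) in the arXiv version). Suppose that $\mathcal N$ and $\mathcal K$ are symmetric, $M\in\mathcal N$, and $\mathcal N\cap M\subseteq\mathcal K\subseteq M$. Then
$$
\mathcal N\cup\{\Psi_{M,M'}(K):K\in\mathcal K,\ M'\in\mathcal N,\ \delta_{M'}=\delta_M\}
$$
is a symmetric set of models.

### 4.2. The forcing

A **block** is a tuple $b=(\delta,\bar v,\bar c,\mathcal E)$ such that, for some $n\ge0$:

- $\delta$ is an infinite countable ordinal, called the *height* of $b$;
- $\bar v\in(\omega_1\setminus\delta)^n$ and $\bar c\in\omega^n$ are injective tuples;
- $\mathcal E$ is a nonempty finite subset of $\mathscr W_{\delta,n}$, and all marginals of its members are nonprincipal.

The vertex $v_j$ of the block has **colour** $c_j$ and **signature**
$$
\{\kappa(W[j]):W\in\mathcal E\},
$$
a finite subset of $\omega$. At each height there is a unique *empty block*, with $n=0$.

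A **pattern** is a finite sequence $z=(b_0,\dots,b_{k-1})$ of blocks $b_i=(\delta_i,\bar v_i,\bar c_i,\mathcal E_i)$ such that:

- whenever $i+1<k$, the ordinal $\delta_i$ and all vertices of $b_i$ are below $\delta_{i+1}$;
- any two vertices of $z$ with the same colour are nonadjacent in $G$ and have the same signature.

The set of all patterns belongs to $H(\theta)$. Isomorphisms fix all patterns in their domains.

A model $N$ **supports $z$ at $i$ via $W$** if
$$
\delta_N=\delta_i,\qquad z{\restriction}i\in N,\qquad W\in\mathcal E_i,\qquad W\text{ fits }(N,\bar v_i).
$$
This depends only on $z{\restriction}(i+1)$.

A **condition** in $\mathbb P$ is a pair $p=(z_p,\mathcal N_p)$, where $z_p$ is a pattern, $\mathcal N_p$ is symmetric, and:

- **(P1)** every $N\in\mathcal N_p$ supports $z_p$ at some $i$ via some $W$;
- **(P2)** for every $i$ and every $W\in\mathcal E_i$, some $N\in\mathcal N_p$ supports $z_p$ at $i$ via $W$.

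Let $f_p$ be the finite proper colouring specified by $z_p$. Define the preorder
$$
q\le p\quad\Longleftrightarrow\quad f_q\supseteq f_p\ \text{ and }\ \mathcal N_q\supseteq\mathcal N_p.
$$
Formally, we also record $\mathbf a$ as an extra coordinate of each condition, so that it is definable from $\mathbb P$. Since $\mathbb P\subseteq H(\theta)$, we have $|\mathbb P|\le2^{\mathfrak c}$.

**Lemma 4.2.** Let $N,N'$ belong to a symmetric set.

(a) If $\delta_N\le\delta_{N'}$, then every pattern in $N$ and every member of $\mathscr W\cap N$ belongs to $N'$.

(b) If $\delta_N<\delta_{N'}$ and $\bar v$ is a tuple from $[\delta_N,\delta_{N'})$, then $F(N,\bar v)\in N'$.

(c) If $\delta_N=\delta_{N'}$, and a model $K\in N$ supports a pattern $z\in N$ at $i$ via $W$, then so does $\Psi_{N,N'}(K)$.

*Proof.* If $\delta_N<\delta_{N'}$, then (S2) gives a model $N''\ni N$ isomorphic to $N'$. It includes $N$ and contains the set $F(N,\bar v)$ of part (b). If the heights are equal, take $N''=N$. The isomorphism from $N''$ to $N'$ fixes all the objects mentioned in (a) and (b), so they belong to $N'$.

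For (c), the support relation is definable in $H(\theta)$ from $\mathbf a$, and $\Psi_{N,N'}$ fixes $\mathbf a$, $z$ and $W$. ∎

**Lemma 4.3.** If $p\in\mathbb P$, $K\in\mathcal N_p$ and $\delta_K\le v<\omega_1$, then some $q\le p$ has $v\in\operatorname{dom}f_q$.

*Proof.* Assume $v\notin\operatorname{dom}f_p$. Let $b_i=(\delta,\bar v,\bar c,\mathcal E)$ be the last block of $z_p$ of height at most $v$, and let $n$ be the length of $\bar v$. Append $v$ to this block, with a colour not used in $z_p$. Replace $\mathcal E$ by
$$
\mathcal E^+=\{\operatorname{ext}(\delta,n,W,F(N,\bar v^\frown v)):\ N\in\mathcal N_p\text{ supports }z_p\text{ at }i\text{ via }W\}.
$$
This is well defined by Lemma 4.1. By (P2), the projections of the members of $\mathcal E^+$ are exactly the members of $\mathcal E$. The old signatures are therefore unchanged, and we obtain a pattern.

Keep the same set of models. Lemma 4.1 gives (P1) and (P2) at height $\delta$, and lower heights are unaffected.

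A model $N'\in\mathcal N_p$ of greater height contains $v$, the old block and the function $\operatorname{ext}$. By Lemma 4.2(b), it contains each $F(N,\bar v^\frown v)$ used above. Hence it contains the new block. So it supports the new pattern via the same ultrafilters as before. ∎

**Lemma 4.4.** Let $\Psi:N\to N'$ be an isomorphism of models fixing $N\cap N'$ pointwise, where $N=N'$ is allowed. Let $p\in\mathbb P\cap N$, and let $b$ be the empty block of height $\delta_N$. Then
$$
\bigl(z_p{}^\frown b,\ \mathcal N_p\cup\Psi[\mathcal N_p]\cup\{N,N'\}\bigr)
$$
is a condition extending $p$.

*Proof.* The set of models is symmetric by the amalgamation lemma, applied to $\{N,N'\}$ and $\mathcal N_p$. Both $N$ and $N'$ contain $z_p$, so they support the new pattern at its last block. Lemma 4.2(c) deals with the models in $\Psi[\mathcal N_p]$. ∎

### 4.3. Properness

Let $\lambda$ be a sufficiently large regular cardinal. If $M^*\prec H(\lambda)$ is countable and contains $\mathbb P$, then $M^*\cap H(\theta)$ is a model.

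**Lemma 4.5.** Let $M^*$ be as above and put $M=M^*\cap H(\theta)$. Every condition $p$ with $M\in\mathcal N_p$ is $(M^*,\mathbb P)$-generic.

*Proof.* Let $D\in M^*$ be dense and let $r\le p$. We must find $q\in D\cap M^*$ compatible with $r$. Extending $r$, we may assume $r\in D$. Write
$$
w=z_r=(b_0,\dots,b_{k-1}),\qquad b_i=(\delta_i,\bar v_i,\bar c_i,\mathcal E_i).
$$
Let $m<k$ be the index with $\delta_m=\delta_M$. By (P1), $w{\restriction}m\in M$.

**Step 1: copies of $w$.** Let $A_k$ be the set of patterns $z_q$, for those $q\in D$ such that:

- $\mathcal N_r\cap M\subseteq\mathcal N_q$;
- $z_q$ has length $k$, and $z_q{\restriction}m=w{\restriction}m$;
- for each $i<k$, the $i$th blocks of $z_q$ and $w$ have the same tuple of colours and the same tuple of signatures.

Colours and signatures are hereditarily finite, so all parameters of this definition belong to $M^*$. For $i=k-1,\dots,m$, put
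$$
A_i=\{z\in A_{i+1}:\ \text{some model }N\text{ with }A_{i+1}\in N\text{ supports }z\text{ at }i\}.
$$
All the sets $A_i$ belong to $M^*\cap H(\theta)=M$.

We have $w\in A_k$. For $m\le i<k$, there is $N\in\mathcal N_r$ of height $\delta_i$ with $M\subseteq N$: take $N=M$ if $i=m$, and use (S2) otherwise. This model contains $A_{i+1}$ and supports $w$ at $i$. By downward induction, $w\in A_m$. By elementarity we can choose $z^m\in A_m\cap M$.

**Step 2: removing conflicts, one block at a time.** Call the vertices of $b_m,\dots,b_{k-1}$ *upper vertices*. For $i=m,\dots,k-1$, we construct $z^{i+1}\in A_{i+1}\cap M$ with $z^{i+1}{\restriction}i=z^i{\restriction}i$ and such that

> $(\ast_i)$ no vertex in block $i$ of $z^{i+1}$ is adjacent to an upper vertex of the same colour.

Suppose that $z^i\in A_i\cap M$ is given. By elementarity there is a model $N\in M^*$ that contains $A_{i+1}$ and supports $z^i$ at $i$, say via $W$. Then $N\subseteq M$, $W\in M$ and $\delta_N<\delta_M$.

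Let $n$ be the length of $\bar c_i$. Let $S\subseteq\omega_1^n$ consist of the vertex tuples of the $i$th blocks of all $z\in A_{i+1}$ with $z{\restriction}i=z^i{\restriction}i$. Then $S\in N$, and $S$ contains the tuple coming from $z^i$. Hence
$$
S\cap\delta_N^n\in W.\tag{3}
$$

Let $j<n$, and let $v$ be an upper vertex whose colour is the $j$th entry of $\bar c_i$. We claim that
$$
\{\bar y\in\delta_N^n:y_j\notin\Gamma(v)\}\in W.\tag{4}
$$

Put $U=W[j]$, and say that $v$ is the $j'$th vertex of $b_l$, where $l\ge m$. The $j$th vertex in block $i$ of $z^i$ has the same signature as the $j$th vertex of $b_i$, by the definition of $A_k$. The latter has the same colour as $v$, and hence the same signature as $v$. So $\kappa(U)$ lies in the signature of $v$. That is, some $W'\in\mathcal E_l$ satisfies
$$
\kappa(W'[j'])=\kappa(U).
$$
Thus $U$ and $W'[j']$ are not adjacent in $G^*$. Their underlying ordinals satisfy $\delta_N<\delta_l$, so
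$$
\Gamma(U)\notin W'[j'].
$$

By (P2), some $N'\in\mathcal N_r$ supports $w$ at $l$ via $W'$. Since $W\in M$, Lemma 4.2(a) gives $W\in N'$, and therefore $\Gamma(U)\in N'$. Applying (2) to $N'$ gives $v\notin\Gamma(U)$. This says that $\Gamma(v)\notin U$, which proves (4).

Choose $\bar y$ in the intersection of the set in (3) and the finitely many sets in (4). Then $\bar y\in S\cap N$, so by elementarity its membership in $S$ has a witness $z^{i+1}\in A_{i+1}\cap N$. This pattern lies in $M$ and has the required properties.

**Step 3: amalgamation.** Put $z=z^k\in A_k\cap M$. Block $i$ is not changed after stage $i$. So no vertex in blocks $m,\dots,k-1$ of $z$ is adjacent to an upper vertex of the same colour. Choose $q\in D\cap M^*$ witnessing $z\in A_k$, and set
$$
z_s=z^\frown(b_m,\dots,b_{k-1}).
$$

We check that $z_s$ is a pattern. All heights and vertices of $z$ lie below $\delta_M=\delta_m$. Vertices of the same colour have the same signature, by the definition of $A_k$. They are nonadjacent if both occur in $z$ or both occur in $w$. Since $z{\restriction}m=w{\restriction}m$, Step 2 covers the remaining case.

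We have $\mathcal N_r\cap M\subseteq\mathcal N_q\subseteq M$. Let $\mathcal N_s$ be the symmetric set given by the amalgamation lemma. It includes $\mathcal N_q\cup\mathcal N_r$. Its members support $z_s$ as follows.

- Members of $\mathcal N_q$ support $z_s$ just as they support its initial segment $z$. So do their copies, by Lemma 4.2(c).
- Members of $\mathcal N_r$ of height below $\delta_M$ support $z_s$ just as they support $w$.
- If $N\in\mathcal N_r$ has height $\delta_l$ with $l\ge m$, then $w{\restriction}l\in N$, and $z\in N$ by Lemma 4.2(a). So $N$ contains the part of $z_s$ preceding $b_l$. It therefore supports $z_s$ at that block via the same ultrafilters as before.

Hence (P1) and (P2) hold for $s=(z_s,\mathcal N_s)$. Since $f_s=f_q\cup f_r$, the condition $s$ extends both $q$ and $r$. ∎

Lemma 4.4 with $N=N'=M$, together with Lemma 4.5, shows that **$\mathbb P$ is proper**.

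**Lemma 4.6.** There are $\aleph_1$ dense subsets of $\mathbb P$ such that any filter meeting them yields a proper colouring of $G$ with countably many colours.

*Proof.* Use the set $\{p:\mathcal N_p\neq\emptyset\}$, which is dense by Lemma 4.4, and the dense sets
$$
D_v=\{p:\ v\in\operatorname{dom}f_p,\ \text{or no }q\le p\text{ has }v\in\operatorname{dom}f_q\}\qquad(v<\omega_1).
$$
Let $\mathcal G$ be a filter meeting them. Fix $p_0\in\mathcal G$ with a model $K\in\mathcal N_{p_0}$.

Suppose that $v\ge\delta_K$ and $p\in\mathcal G\cap D_v$. Applying Lemma 4.3 to a common extension of $p$ and $p_0$ rules out the second alternative in $D_v$. So $v\in\operatorname{dom}f_p$.

Thus $\bigcup_{p\in\mathcal G}f_p$ is a proper colouring of all but countably many vertices. Give the remaining vertices distinct new colours. ∎

## 5. Proof of Theorem B

By properness and Lemma 4.6, **PFA implies (N)**.

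To prove consistency from ZFC alone, we use Shelah's $\aleph_2$-properness isomorphism condition ($\aleph_2$-p.i.c.) [14, Chapter VIII, Definition 2.1]. That condition requires the conclusion of the next lemma only under additional hypotheses on $M_0\cap\omega_2$ and $M_1\cap\omega_2$. So the lemma shows that $\mathbb P$ has the $\aleph_2$-p.i.c.

**Lemma 5.1.** Let $M_0,M_1\prec H(\lambda)$ be countable and contain $\mathbb P$. Let $h:M_0\to M_1$ be an isomorphism fixing $M_0\cap M_1$ pointwise, and let $p\in\mathbb P\cap M_0$. Then there is $q\le p,h(p)$ that is generic over both $M_0$ and $M_1$ and satisfies
$$
q\Vdash\ \forall r\in\mathbb P\cap M_0\ \ \bigl(r\in\dot{\mathcal G}\iff h(r)\in\dot{\mathcal G}\bigr),
$$
where $\dot{\mathcal G}$ names the generic filter.

*Proof.* Put $N_i=M_i\cap H(\theta)$. Since $\mathbf a\in M_0\cap M_1$, the map $h$ restricts to an isomorphism of models $N_0\to N_1$. For $r\in\mathbb P\cap M_0$ we have $h(r)=(z_r,h[\mathcal N_r])$.

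Let $q$ be the condition given by Lemma 4.4 for $p$ and this isomorphism. It extends $p$ and $h(p)$, and it is generic over both $M_i$ by Lemma 4.5.

Suppose that $s\le q$ and $s\le r$, where $r\in\mathbb P\cap M_0$. Then $N_0,N_1\in\mathcal N_s$ and $\mathcal N_r\subseteq\mathcal N_s\cap N_0$. By (S3), $h[\mathcal N_r]\subseteq\mathcal N_s$. Also $f_{h(r)}=f_r\subseteq f_s$, so $s\le h(r)$. This gives one implication, and the same argument for $h^{-1}$ gives the other. ∎

We quote the following theorem.

**Shelah's iteration theorem** ([14, Chapter III, §3, and Chapter VIII, §2]; see also [1]). Assume CH. Let $(\mathbb P_\alpha)_{\alpha\le\omega_2}$ be a countable support iteration whose iterands are forced to be proper and to have the $\aleph_2$-p.i.c. Then every $\mathbb P_\alpha$ is proper and has the $\aleph_2$-chain condition. For $\alpha<\omega_2$, it also preserves CH.

Start with a model of GCH and perform a countable support iteration of length $\omega_2$. At each stage a bookkeeping function supplies a name for a graph on $\omega_1$. If the graph is $\varepsilon$-filling for some $\varepsilon>0$, force with its poset from Section 4, as computed at that stage. Otherwise force trivially.

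By Section 4.3 and Lemma 5.1, the iteration theorem applies. So $\omega_1$ and $\omega_2$ are preserved, and CH holds at all intermediate stages. Each iterand therefore has size at most $2^{\aleph_1}$. The usual induction, using the chain condition and $\aleph_2^{\aleph_1}=\aleph_2$, shows that each $\mathbb P_\alpha$ has a dense subset of size at most $\aleph_2$ and forces $2^{\aleph_1}=\aleph_2$. Hence the bookkeeping can be arranged so that every graph on $\omega_1$ in an intermediate model is treated at a later stage.

By the $\aleph_2$-chain condition, every graph on $\omega_1$ in the final model belongs to an intermediate model. Being $\varepsilon$-filling is absolute, since it concerns only finite sets of vertices. So every such graph that is $\varepsilon$-filling receives a countable colouring at some stage, by Lemma 4.6, and keeps it.

Thus (N) holds in the final model. This completes the proof of Theorem B and of the Corollary. ∎

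**Remark.** The proofs give independence for each fixed $\varepsilon\in(0,\frac13]$. For $\varepsilon\ge\frac12$ there is no example, because a $\frac12$-filling graph has no odd cycle. For $\frac13<\varepsilon<\frac12$, Theorem B shows that there is consistently no example; we do not determine whether CH provides one.
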